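\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algo}{Algorithm}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\Pm}{\mathcal P}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\xd}{x^\dagger}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\Var}{\operatorname{Var}}

\title{Polynomial-time sampling by an annealed\\ Metropolis--Hastings algorithm in infinite dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

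\begin{document}
\maketitle

\begin{abstract}
We consider the cost of sampling the posterior of a nonlinear inverse problem with a Gaussian prior on a function space, as the noise level $\eps$ tends to zero. The preconditioned Crank--Nicolson (pCN) algorithm is known to be insensitive to the discretisation dimension. For nonconvex likelihoods, however, guarantees that are polynomial in $1/\eps$ have relied on an initial point close to the truth.

We show that no such point is needed, and that tractability is governed by the posterior contraction rate $\eps^\beta$, with a sharp threshold at $\beta=1/2$. Let the forward map be twice continuously differentiable and let $\beta>1/2$. Then an annealed pCN algorithm, started from the prior and using no derivatives or tuning, samples the posterior with vanishing total variation error in at most $\eps^{-5}$ steps, independently of the dimension. This holds for almost every truth under the prior and for every truth in the Cameron--Martin space. For each $\beta<1/2$ there are forward maps for which every black-box algorithm needs exponentially many evaluations. We verify the contraction hypothesis, at almost every truth, for Darcy flow and for the non-Abelian X-ray transform under any Gaussian prior with $C^9$ sample paths.
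\end{abstract}

\section{Introduction}

This article asks how many likelihood evaluations are needed to sample the posterior distribution of a nonlinear inverse problem on a function space. Such posteriors arise whenever a coefficient of a differential equation is inferred from noisy observations [Stuart (2010), Nickl (2023)]. Two parameters can make the task hard: the dimension $m$ of the discretisation, and the noise level $\eps$. A useful bound on the cost has to control both.

Let $\gamma$ be a centred Gaussian measure on a separable Banach space $(\X,\|\cdot\|)$, and let $G$ map $\X$ into a separable Hilbert space $(\Y,|\cdot|)$. We observe
\begin{equation}\label{eq:data}
y=G(\xd)+\eps W,
\end{equation}
where $\xd$ is the unknown truth and $W$ is white noise on $\Y$. The posterior is
\begin{equation}\label{eq:post}
\mu(dx)\propto e^{-\Phi(x)}\gamma(dx),\qquad
\Phi(x)=\eps^{-2}\Bigl(\tfrac12|G(x)|^2-\langle y,G(x)\rangle\Bigr).
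\end{equation}
The standard sampler for \eqref{eq:post} is the preconditioned Crank--Nicolson (pCN) algorithm [Beskos et al.\ (2008), Cotter et al.\ (2013)]. Hairer, Stuart and Vollmer (2014) proved that, under growth and regularity conditions on $\Phi$, its spectral gap is bounded below uniformly in $m$. Their theorem concerns a fixed $\Phi$ and leaves the dependence on $\eps$ open. This dependence can be very bad. The potential is nonconvex and of size $\eps^{-2}$, and local Markov chains may need exponential time to find the bulk of a posterior [Bandeira et al.\ (2023)].

We show that the question is decided by a statistical quantity, the rate at which the posterior contracts around the truth. We anneal by adding noise to the data and removing it gradually while pCN runs. Our results are as follows; precise statements are Theorems \ref{thm:main}, \ref{thm:gauss}, \ref{thm:lower}, \ref{thm:darcy} and \ref{thm:xray} and Corollary \ref{cor:dim}.

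\begin{claim}
Suppose that $G$ is twice continuously differentiable and that the posterior contracts at rate $\eps^\beta$ with $\beta>1/2$. Then, for $\gamma$-almost every truth and for every truth in the Cameron--Martin space:
\begin{enumerate}
\item[I.] annealed pCN, started from the prior, samples the posterior with vanishing total variation error in at most $\eps^{-5}$ steps;
\item[II.] the same number of steps suffices for all sufficiently fine discretisations;
\item[III.] the posterior is asymptotically Gaussian in total variation.
\end{enumerate}
If $\beta>2/3$, there is no restriction on the truth. Moreover:
\begin{enumerate}
\item[IV.] for each $\beta<1/2$ there are forward maps with contraction rate $\eps^\beta$ whose posteriors no black-box algorithm can sample with $\exp(\eps^{-c})$ evaluations, for some $c>0$;
\item[V.] the contraction hypothesis holds at almost every truth for Darcy flow and for the non-Abelian X-ray transform, under any sufficiently smooth Gaussian prior.
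\end{enumerate}
\end{claim}

The threshold has a simple explanation. On a ball of radius $\eps^\beta$ the nonlinear part of $G$ has size $\eps^{2\beta}$. If $\beta>1/2$, it is hidden by the noise. The posterior is then nearly Gaussian on a ball which the chain does not leave, and annealing carries the chain from each such ball into the next. The first ball is found at a noise level so large that blind search is cheap. If $\beta<1/2$, the nonlinear part is visible in the data and can encode a function that is hard to invert.

The main difficulty in making this rigorous is that contraction is assumed only for the nonlinear problem and only in probability. Annealing needs very small errors at all noise levels simultaneously. We use log-concavity first to transfer contraction to the linearised problem and then to amplify it. As a result we need no assumption on the invertibility of $DG$, on the Hessian of $\Phi$, or on an effective dimension.

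\subsection{Literature review}

Earlier work on the cost of sampling \eqref{eq:post} falls into three groups.
\begin{enumerate}
\item[(1)] \emph{Dimension-independent bounds.} Besides Hairer, Stuart and Vollmer (2014), see Rudolf and Sprungk (2018), and recently Kim and Rao (2026) for quasiconvex potentials and Carigi et al.\ (2026) for multiproposal algorithms. Andrieu et al.\ (2024) obtain an explicit polynomial gap for pCN when $\Phi$ is smooth, convex and minimised at the origin. These results give no polynomial dependence on $\eps$ for general nonlinear forward maps.
\item[(2)] \emph{Polynomial bounds from a warm start.} Belloni and Chernozhukov (2009) analysed Metropolis algorithms for nearly Gaussian posteriors. For PDE models, the closest work is Nickl and Wang (2024), extended by Bohr and Nickl (2024) and in Nickl (2023). These authors use truncated priors, rescaled with the sample size, and assume a lower bound on the linearised operator. They run a Langevin algorithm on a convexified potential, from a point close to the truth. Such points have been constructed for particular equations from their special structure [Nickl and Wang (2024), Wang (2026)].
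\item[(3)] \emph{Lower bounds.} Bandeira et al.\ (2023) construct regression models in which pCN and related chains, run at a fixed noise level from a cold start, need exponential time.
\end{enumerate}
Where they apply, the results in (2) have explicit nonasymptotic error bounds, which ours do not. Our contribution is a cold-start guarantee for a general forward map, a fixed infinite dimensional prior and a derivative-free algorithm, together with the matching lower bound. We know of no earlier result of this kind.

Several ingredients are borrowed. Annealing through a sequence of posteriors goes back to Neal (2001) and Chopin (2002), and is combined with pCN in Kantas, Beskos and Jasra (2014). Annealing by adding measurement noise is analysed for linear measurements by Xun, Gupta and Price (2025). A global search at coarse resolution followed by local refinement appears in deterministic inversion [de Hoop, Qiu and Scherzer (2015), Alberti and Santacesaria (2022)]. Our mixing estimate at a single noise level follows the isoperimetric method of Lov\'asz and Simonovits (1993), as adapted to pCN by Andrieu et al.\ (2024). Gaussian approximations of small-noise posteriors are studied under other hypotheses by Schillings, Sprungk and Wacker (2020) and Helin and Kretschmann (2022). Finally, $\beta>1/2$ is the familiar ``faster than $n^{-1/4}$'' condition of semiparametric statistics, with $n=\eps^{-2}$.

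\subsection{Outline}

Section \ref{sec:main} specifies the algorithms, states the main results and proves the lower bound. The positive results are proved in Section \ref{sec:proofs}, whose key steps are Lemma \ref{lem:lincontr} and Proposition \ref{prop:local}. Section \ref{sec:apps} derives the contraction hypothesis from stability estimates and treats the two examples. Section \ref{sec:concl} concludes. The facts about Gaussian measures that we use are collected in the Appendix.

\section{Main results}\label{sec:main}

To simplify notation we consider the noise levels $\eps=1/j$, $j\in\mathbb N$. We write $y_j$, $\Phi_j$ and $\mu_j$ for the corresponding data, potential and posterior. The level of the actual data is denoted by $J$.

\subsection{Algorithms}

\begin{algo}[One pCN step with potential $\Phi$ and step size $\delta\in(0,\frac12]$]
From the state $x$, draw $\xi\sim\gamma$ and set $x'=\sqrt{1-2\delta}\,x+\sqrt{2\delta}\,\xi$. Move to $x'$ with probability $1\wedge\exp(\Phi(x)-\Phi(x'))$, and otherwise stay at $x$.
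\end{algo}

\begin{algo}[Annealed pCN]\label{alg:anneal}
Given $y_J$ with $J\ge2$, put $j_0=\lceil(\log J)^{1/4}\rceil$.
\begin{enumerate}
\item For $j=J,\dots,j_0+1$, draw an independent white noise $W_j'$ and set
\[
y_{j-1}=y_j+\bigl((j-1)^{-2}-j^{-2}\bigr)^{1/2}W_j'.
\]
\item Draw an initial state from $\gamma$. Apply $J$ pCN steps with potential $\Phi_{j_0}$ and $\delta=\frac12$.
\item For $j=j_0+1,\dots,J$, apply $j^4$ pCN steps with potential $\Phi_j$ and $\delta=j^{-3}$.
\end{enumerate}
Return the final state.
\end{algo}

Algorithm \ref{alg:anneal} makes at most $J^5=\eps^{-5}$ steps, and each needs one new evaluation of $G$. None of its parameters depends on $G$, $\gamma$ or $\beta$. We denote by $\lambda_J$ the law of its output given $y_J$.

\subsection{Preliminaries}

Let $(H,|\cdot|_H)$ be the Cameron--Martin space of $\gamma$. We write $B(x,r)$ for closed balls in $\X$, and $\tv(\nu,\nu')=\sup_S|\nu(S)-\nu'(S)|$.

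Let $(\V,\|\cdot\|_+)$ be a Hilbert space with a dense Hilbert--Schmidt embedding into $\Y$, normalised so that $|v|\le\|v\|_+$. Its dual $(\V',\|\cdot\|_-)$ contains $\Y$, and $W$ is a Gaussian random element of $\V'$ with Cameron--Martin space $\Y$.

\begin{assumption}\label{ass}
The map $G:\X\to\V$ is twice continuously Fr\'echet differentiable.
\end{assumption}

No growth condition is imposed. The potentials $\Phi_j$ are continuous. For data consisting of pure noise, the normalising constant in \eqref{eq:post} has mean one. The law of such data is equivalent to that of \eqref{eq:data}, so $\mu_j$ is almost surely well defined.

We put all levels on one probability space. Let $\mathsf B$ be a Brownian motion in $\V'$ with $\mathsf B(1)$ distributed as $W$, and set
\[
y_j=G(\xd)+\mathsf B(j^{-2})=G(\xd)+j^{-1}W_j .
\]
Each $W_j$ is a white noise, and $(y_j)_{j_0\le j\le J}$ has the same law as the sequence produced by Algorithm \ref{alg:anneal}. We write $\PP_{\xd}$ for the law with a fixed truth, and $\PP$ for the law under which $\xd\sim\gamma$. Under $\PP$, the measure $\mu_j$ is the conditional law of $\xd$ given $\mathcal F_j=\sigma(y_1,\dots,y_j)$.

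\begin{defn}
The posterior \emph{contracts at $\xd$ with exponent $\beta>0$} if $\mu_j(B(\xd,j^{-\beta}))\to1$ in $\PP_{\xd}$-probability.
\end{defn}

The next lemma is a version of Doob's consistency argument. The estimators in it need not be computable.

\begin{lem}\label{lem:doob}
Suppose that there are estimators $\hat x_j=\hat x_j(y_j)$ such that, $\PP$-almost surely, $\|\hat x_j-\xd\|\le\frac12j^{-\beta}$ for all large $j$. Then the posterior contracts with exponent $\beta$ at $\gamma$-almost every $\xd$.
\end{lem}

\begin{proof}
Since $\xd=\lim\hat x_j$, the events $E_k=\{\|\hat x_i-\xd\|\le\frac12i^{-\beta}\text{ for all }i\ge k\}$ belong to $\mathcal F_\infty$ up to null sets. On $E_k$ we have, for $j\ge k$,
\[
\mu_j\bigl(B(\xd,j^{-\beta})\bigr)\ge\mu_j\bigl(B(\hat x_j,\tfrac12j^{-\beta})\bigr)\ge\PP(E_k\mid\mathcal F_j).
\]
By L\'evy's theorem the right side tends to $1$ almost surely on $E_k$. The union of the $E_k$ has probability one, and Fubini's theorem completes the proof.
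\end{proof}

\subsection{Polynomial complexity above the threshold}

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold. There is a Borel set $\X_0\supset H$ with $\gamma(\X_0)=1$ that has the following property. Suppose that the posterior contracts at $\xd$ with exponent $\beta$, and that either
\begin{enumerate}
\item[(a)] $\beta>1/2$ and $\xd\in\X_0$, or
\item[(b)] $\beta>2/3$.
\end{enumerate}
Then the output of Algorithm \ref{alg:anneal} satisfies
\[
\lim_{J\to\infty}\E_{\xd}\,\tv(\lambda_J,\mu_J)=0 .
\]
\end{theorem}

The proof is completed in Section \ref{sub:end}. It compares $\mu_j$ with the Gaussian measure $N_j$ obtained by replacing $G(x)$ with $G(\xd)+DG(\xd)(x-\xd)$ in \eqref{eq:post}. This measure is used only in the analysis. The comparison has a consequence of independent interest.

\begin{theorem}\label{thm:gauss}
Under the hypotheses of Theorem \ref{thm:main}, $\E_{\xd}\,\tv(\mu_j,N_j)\to0$.
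\end{theorem}

\begin{proof}
Proposition \ref{prop:local} shows that $N_j$ is asymptotically equal, in total variation, to $\mu_j$ conditioned on a ball containing $B(\xd,j^{-\beta})$. The posterior mass of this ball tends to one in probability.
\end{proof}

Algorithm \ref{alg:anneal} runs on $\X$ itself, and its guarantee passes to discretisations. Let $P_m$ truncate a Karhunen--Lo\`eve expansion of $\gamma$ after $m$ terms, and let $\gamma_m$ be the image of $\gamma$ under $P_m$. Define $\mu_J^m$ and $\lambda_J^m$ as before, with $\gamma_m$ in place of $\gamma$.

\begin{cor}\label{cor:dim}
Under the hypotheses of Theorem \ref{thm:main},
\[
\lim_{J\to\infty}\limsup_{m\to\infty}\E_{\xd}\,\tv(\lambda_J^m,\mu_J^m)=0 .
\]
\end{cor}

\begin{proof}
Fix $J$. Run both algorithms with the same randomness, truncating each draw from $\gamma$. Every state and proposal is a finite linear combination of these draws, and hence is the limit of its truncations. The potentials are continuous, so almost surely all acceptance decisions agree for large $m$. Therefore the expected distance between $\lambda_J^m$ and the image of $\lambda_J$ under $P_m$ tends to zero.

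For pure noise data, $e^{-\Phi_J\circ P_m}$ and $e^{-\Phi_J}$ both have integral one with respect to the product of $\gamma$ and the law of the data. By Scheff\'e's lemma the first converges to the second in $L^1$. By equivalence of the laws of the data, the distance between $\mu_J^m$ and the image of $\mu_J$ tends to zero in $\PP_{\xd}$-probability. Taking images does not increase $\tv$, so the upper limit in $m$ is at most $\E_{\xd}\tv(\lambda_J,\mu_J)$.
\end{proof}

\subsection{Exponential complexity below the threshold}

A \emph{black-box algorithm with $q$ queries} receives $y_J$ and adaptively chooses $q$ points of $\X$, at each of which it is told $G$, $DG$ and $D^2G$. It then returns a point of $\X$. It may be randomised and may compute without restriction. Within this subsection $\lambda_J$ is the law of its output given $G$ and $y_J$.

\begin{theorem}\label{thm:lower}
For every $\beta\in(0,\frac12)$ there are $c>0$, spaces $\X,\Y,\V$, a Gaussian prior $\gamma$ and a random forward map $G$ with the following properties.
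\begin{enumerate}
\item[(1)] Every realisation of $G$ satisfies Assumption \ref{ass}, with $DG$ and $D^2G$ bounded on $\X$ by a deterministic constant. Its posterior contracts with exponent $\beta$ at $\gamma$-almost every truth.
\item[(2)] Every black-box algorithm with at most $\exp(J^c)$ queries satisfies $\E\,\tv(\lambda_J,\mu_J)\to1$. The expectation is over $G$, an independent $\xd\sim\gamma$ and the noise.
\end{enumerate}
\end{theorem}

\begin{proof}
We perturb an ill-posed linear map by a small random function, and use the classical fact that a random function is hard to invert.

\emph{Construction.} Fix $p\ge1$ so large that $\beta':=(2p-1)/(4p+16)>\beta$. For $k\ge1$ put
\[
D_k=2^k,\quad a_k=D_k^{-p},\quad \theta_k=D_k^{-2p-8},\quad b_k=\theta_{k+1}/a_k,\quad c_k=a_k^2D_k^{-7}=\theta_kD_k .
\]
Let $\X$ and $\Y$ be the $\ell^2$-sums of the spaces $\mathbb R^{D_k}$ and $\mathbb R^{2D_k}$, and let $\|v\|_+^2=\sum_kD_k^2|v_k|^2$. The embedding of $\V$ is Hilbert--Schmidt because $\sum_kD_k^{-1}<\infty$. Under $\gamma$ the blocks $x_k$ are independent with law $\mathcal N(0,a_k^2I)$.

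Let $\chi_k:\mathbb R^{D_k}\to[0,1]$ be a product of smooth one-dimensional cut-offs. Each factor is supported in $(-\frac12,\frac12)$, equals one on $\{|u|\le\frac12-D_k^{-2}\}$, and has first and second derivatives of size $O(D_k^2)$ and $O(D_k^4)$. Choose independent uniform \emph{labels} $\sigma_k(z)\in\{-1,1\}^{D_k}$ for $z\in\mathbb Z^{D_k}$, and define the $k$th block of $G$ by
\[
G_k(x)=\Bigl(b_kx_k,\ c_k\sum_{z}\chi_k(x_k/a_k-z)\,\sigma_k(z)\Bigr).
\]
We call the lattice point nearest to $x_k/a_k$ the \emph{cell} of $x$. Only this point contributes to the sum near $x$.

\emph{Proof of (1).} We have $\|D^2\chi_k\|=O(D_k^5)$. Hence the second derivative of $G_k$, as a map into $\V$, is $O(D_k\cdot c_ka_k^{-2}\cdot D_k^{1/2}\cdot D_k^5)=O(D_k^{-1/2})$. The first derivative and $G_k(0)$ obey the same bound. These bounds are summable, which gives the regularity.

Given $\eps=1/j$ small, let $k$ satisfy $\theta_{k+1}<\eps\le\theta_k$. Then
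\begin{equation}\label{eq:Dk}
D_k\ge\tfrac12\eps^{-1/(2p+8)}.
\end{equation}
For $i<k$, estimate $\xd_i$ by dividing the first half of the $i$th block of the data by $b_i$. For $i\ge k$, estimate it by zero. Under $\PP$ the error is a centred Gaussian vector with second moment
\[
\sum_{i<k}D_ia_i^2(\eps/\theta_{i+1})^2+\sum_{i\ge k}D_ia_i^2=O(D_k^{1-2p})=O(\eps^{2\beta'}).
\]
All its moments are comparable. By the Borel--Cantelli lemma, Lemma \ref{lem:doob} applies.

\emph{Proof of (2).} Let $\eps=1/J$, choose $k$ as above and write $D=D_k$. Let $z^\dagger$ be the cell of $\xd$ in block $k$, and let $\ell^\dagger=\sigma_k(z^\dagger)$. With probability $1-O(1/D)$ we have $\chi_k(\xd_k/a_k-z^\dagger)=1$. On this event the second half of the $k$th block of the data is $c_k\ell^\dagger$ plus noise. Since $c_k/\eps\ge D$, its vector of signs $\hat\ell$ equals $\ell^\dagger$ with probability $1-O(1/D)$. Let $S$ be the set of points whose cell has label $\hat\ell$. Then
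\[
\E\,\mu_J(S)=\PP(\xd\in S)\to1 .
\]

Realise $\sigma_k$ by taking independent uniform labels $\sigma'(z)$ and overwriting the one at $z^\dagger$ by an independent uniform $\ell^\dagger$. Consider a reference run of the algorithm in which queries are answered using $\sigma'$, and in which the second half of the $k$th block of the data is $c_k\ell^\dagger$ plus noise. Let $z_1,\dots,z_{q+1}$ be the cells of its queries and of its output.

The reference run learns about $z^\dagger$ only from the first half of the $k$th block. Given this half, the coordinates of $\xd_k/a_k$ are independent Gaussians with variance at least $\frac12$, because $a_kb_k<\eps$. So every cell has conditional probability at most $\pi^{-D/2}$, and
\[
\PP(z_i=z^\dagger\text{ for some }i)\le(q+1)\pi^{-D/2}.
\]
Each newly visited cell carries a fresh uniform label, so
\[
\PP(\sigma'(z_i)=\ell^\dagger\text{ for some }i)\le(q+1)2^{-D}.
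\]
Outside these two events and an event of probability $O(1/D)$, the true run coincides with the reference run and its output is not in $S$. Thus $\E\lambda_J(S)\to0$ whenever $q\le e^{D/2}$. By \eqref{eq:Dk}, any $c<1/(2p+8)$ will do.
\end{proof}

\section{Polynomial complexity: Proofs}\label{sec:proofs}

Throughout this section $\xd$ is fixed and satisfies the hypotheses of Theorem \ref{thm:main}. The set $\X_0$ is defined in \eqref{eq:X0}. Contraction implies that $\xd$ lies in the support of $\gamma$. We may decrease $\beta$, so we assume $\beta<1$. Put $\kappa=\beta-\frac12$ in case (a) and $\kappa=1-\beta$ in case (b). In both cases $0<\kappa<2\beta-1$. Fix $a>0$ with
\begin{equation}\label{eq:a}
\kappa+4a<2\beta-1,
\end{equation}
and set
\[
r_j=j^{-\beta},\qquad \rho_j=j^{a-\beta},\qquad B_j=B(\xd,\rho_j),\qquad B_j'=B(\xd,5r_j).
\]
All statements concern large $j$, so that $B_j'\subset B_j$. Constants $C,c>0$ do not depend on $j$.

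\subsection{The linearised posterior}

Write $h=x-\xd$, $g=G(x)-G(\xd)$, $A=DG(\xd)$ and $R=g-Ah$, all regarded as functions of $x$. There are $\rho_*>0$ and $L<\infty$ such that, on $B(\xd,\rho_*)$, the map $G$ is $L$-Lipschitz into $\V$ and $\|R\|_+\le L\|h\|^2$. Put
\[
\Psi_j=\tfrac12j^2|g|^2-j\langle W_j,g\rangle,\qquad
\bar\Psi_j=\tfrac12j^2|Ah|^2-j\langle W_j,Ah\rangle .
\]
Then $\Psi_j=\Phi_j-\Phi_j(\xd)$, so $\mu_j\propto e^{-\Psi_j}\gamma$ and $N_j\propto e^{-\bar\Psi_j}\gamma$. The normalised residuals of the two models are
\[
e_j=W_j-jg=j\bigl(y_j-G(x)\bigr),\qquad \bar e_j=W_j-jAh .
\]
Expanding the square gives $\mu_j\propto e^{\Lambda_j}N_j$, where
\[
\Lambda_j=j\langle e_j,R\rangle+\tfrac12j^2|R|^2=j\langle\bar e_j,R\rangle-\tfrac12j^2|R|^2 .
\]
Let $d_j=Lj\rho_j^2$. By \eqref{eq:a},
\begin{equation}\label{eq:d}
d_j\,j^{\kappa+2a}\to0 .
\end{equation}
On $B_j$ we have $j\|R\|_+\le d_j$, and therefore
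\begin{equation}\label{eq:Lambda}
\|e_j-\bar e_j\|_-\le d_j,\qquad
|\Lambda_j|\le d_j\bigl(1+\|e_j\|_-\wedge\|\bar e_j\|_-\bigr).
\end{equation}

\begin{lem}\label{lem:N}
The measure $N_j$ is Gaussian. Its covariance is deterministic, and its mean is a continuous affine function of $W_j$. Its Cameron--Martin unit ball is contained in that of $\gamma$, and $\Var_{N_j}(j\langle v,Ax\rangle)\le|v|^2$ for every $v\in\Y$.
\end{lem}

\begin{proof}
The restriction of $A$ to $H$ is compact. Choose an orthonormal basis $(\varphi_i)$ of $H$ such that the $A\varphi_i$ are orthogonal in $\Y$, and let $s_i=|A\varphi_i|$. Under $\gamma$ we have $x=\sum\xi_i\varphi_i$ with independent standard normal $\xi_i$. Up to a constant,
\[
\bar\Psi_j=\sum_i\bigl(\tfrac12j^2s_i^2\xi_i^2-\ell(\varphi_i)\xi_i\bigr),\qquad
\ell(x)=j\langle W_j+jA\xd,Ax\rangle .
\]
The functional $\ell$ is continuous on $\X$, so $\sum\ell(\varphi_i)^2<\infty$. Under $N_j$ the $\xi_i$ are thus independent and normal, with variances $(1+j^2s_i^2)^{-1}\le1$ and means $\ell(\varphi_i)/(1+j^2s_i^2)$. All assertions follow; the last one uses Bessel's inequality.
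\end{proof}

\subsection{Contraction of the linearised posterior}

We first control the residual near the truth. Under $\PP$, a sample $x$ from $\mu_j$ has the same joint law with $y_j$ as $\xd$. Hence $e_j(x)$ is a white noise, and $\E\int\exp\|e_j\|_-\,d\mu_j=\E\exp\|W\|_-<\infty$. It follows that the set
\begin{equation}\label{eq:X0}
\X_0=H\cup\Bigl\{\xd:\ \sum_jj^{-2}\,\E_{\xd}\!\int\exp\|e_j\|_-\,d\mu_j<\infty\Bigr\}
\end{equation}
has full prior measure.

\begin{lem}\label{lem:res}
With probability tending to one, at least one of the two measures $\nu=\mu_j(\cdot\mid B_j')$ and $\nu=N_j(\cdot\mid B_j')$ satisfies
\begin{equation}\label{eq:res}
\int\exp\bigl(j^{-\kappa}\|e_j\|_-\bigr)\,d\nu\le j^3 .
\end{equation}
\end{lem}

\begin{proof}
In case (b) we have $\|e_j\|_-\le\|W_j\|_-+5Lj^{\kappa}$ on $B_j'$, and the claim is immediate.

Suppose that the series in \eqref{eq:X0} converges. By Markov's inequality, $\int\exp\|e_j\|_-\,d\mu_j\le j^2$ with probability tending to one. Since $\mu_j(B_j')\to1$ in probability, the first measure satisfies \eqref{eq:res}.

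It remains to treat $\xd\in H$, where we use the second measure. Let $\ell^\dagger$ be the measurable linear functional associated with $\xd$. Its variance is $|\xd|_H^2$ under $\gamma$, and no larger under $N_j$. For $w\in\V'$ and $t\in[0,1]$ define
\[
\nu_{w,t}(dh)\propto\mathbf 1_{\{\|h\|\le5r_j\}}\exp\bigl(-\tfrac12j^2|Ah|^2+j\langle w,Ah\rangle-t\ell^\dagger(h)\bigr)\gamma(dh).
\]
By the Cameron--Martin formula, the law of $h$ under $N_j(\cdot\mid B_j')$ is $\nu_{W_j,1}$. Each $\nu_{w,t}$ is a Gaussian measure with the covariance of $N_j$, conditioned on a convex set. Put $\ell_v(h)=j\langle v,Ah\rangle$ for $v\in\Y$. By Lemmas \ref{lem:N} and \ref{lem:BL}, under $\nu_{w,t}$ we have $\Var(\ell_v)\le|v|^2$ and $\Var(\ell^\dagger)\le|\xd|_H^2$.

Let $M_v(w,t)$ be the mean of $\ell_v$ under $\nu_{w,t}$. Its derivative in $w$ along $u\in\Y$ is the covariance of $\ell_v$ and $\ell_u$, which is at most $|v||u|$ in absolute value. Likewise $|\partial_tM_v|\le|v||\xd|_H$. By symmetry, $M_v(\cdot,0)$ is odd. The Gaussian Poincar\'e inequality therefore gives $\E M_v(W_j,0)^2\le|v|^2$, and so
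\[
\E\int\ell_v^2\,d\nu_{W_j,1}\le\bigl(1+(1+|\xd|_H)^2\bigr)|v|^2 .
\]
Sum this over an orthonormal basis of $\V$. Since the embedding is Hilbert--Schmidt, we obtain $\E\int\|\bar e_j\|_-^2\,d\nu\le C$ for $\nu=N_j(\cdot\mid B_j')$. Hence, with probability tending to one, $\nu(\|\bar e_j\|_-\le j^\kappa/4)\ge\frac23$. The law of $\bar e_j$ under $\nu$ is log-concave, so Lemma \ref{lem:borell} gives $\int\exp(j^{-\kappa}\|\bar e_j\|_-)\,d\nu\le C_0$. Now use \eqref{eq:Lambda}.
\end{proof}

The next lemma turns contraction of $\mu_j$ in probability into an almost sure exponential bound for $N_j$. Define
\[
U_j=\max\Bigl\{\frac{\|h\|}{r_j},\ \frac{\|\bar e_j\|_-}{2j^{\kappa+a}}\Bigr\}.
\]

\begin{lem}\label{lem:lincontr}
Almost surely, $\int\exp(U_j/4)\,dN_j\le j^2$ for all large $j$.
\end{lem}

\begin{proof}
Let $E_j=\{x\in B_j':\|e_j\|_-\le j^{\kappa+a}\}$. By \eqref{eq:d} and \eqref{eq:Lambda}, $\Lambda_j\to0$ uniformly on $E_j$. On $B_j'\setminus E_j$,
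\[
e^{|\Lambda_j|}\le\exp\bigl(1+\tfrac12j^{-\kappa}\|e_j\|_-\bigr)\le e^{1-j^a/2}\exp\bigl(j^{-\kappa}\|e_j\|_-\bigr).
\]
So a measure $\nu$ satisfying \eqref{eq:res} has $\int_{B_j'\setminus E_j}e^{|\Lambda_j|}\,d\nu\le j^3e^{1-j^a/2}$. The other measure in Lemma \ref{lem:res} is proportional to $e^{\Lambda_j}\nu$ or to $e^{-\Lambda_j}\nu$. Consequently, in probability, the total variation distance between the two tends to zero and both give mass tending to one to $E_j$. Combining this with contraction of $\mu_j$ yields
\[
N_j\bigl(B(\xd,r_j)\cap E_j\bigm|B_j'\bigr)\to1\quad\text{in probability.}
\]
Lemma \ref{lem:global} removes the conditioning. It shows that $N_j(B(\xd,r_j))\ge0.72$, and hence that $N_j(B(\xd,r_j)\cap E_j)\ge0.7$, with probability tending to one. By \eqref{eq:Lambda}, $U_j\le1$ on the latter set.

Now draw $W_j$ and then $x\sim N_j$. By Lemma \ref{lem:N}, the pair $(h,\bar e_j)$ is Gaussian in $\X\times\V'$, and $U_j$ is a continuous seminorm of this pair. We have just shown that $U_j\le1$ with probability at least $\frac23$ for large $j$. Lemma \ref{lem:borell} gives $\E_{\xd}\int\exp(U_j/4)\,dN_j\le C_0$. Markov's inequality and the Borel--Cantelli lemma complete the proof.
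\end{proof}

The chain will follow the local posteriors $\pi_j=\mu_j(\cdot\mid B_j)$. Put $\zeta_j=\exp(-j^{a/2})$.

\begin{prop}\label{prop:local}
Almost surely there are Borel sets $\Gamma_j\subset B(\xd,\rho_j/2)$ such that
\[
N_j(\Gamma_j^c)+\pi_j(\Gamma_j^c)\le\zeta_j\quad\text{for all large }j,
\qquad\text{and}\qquad
\sup_{\Gamma_j}\Bigl|\frac{d\pi_j}{dN_j}-1\Bigr|\to0 .
\]
\end{prop}

\begin{proof}
Take $\Gamma_j=\{U_j\le j^a/2\}$, which lies in $B(\xd,\rho_j/2)$. On $B_j$ we have $|\Lambda_j|\le d_j(1+2j^{\kappa+a}U_j)$. By \eqref{eq:d}, this tends to zero uniformly on $\Gamma_j$, and it is at most $1+U_j/8$ on $B_j$. Lemma \ref{lem:lincontr} gives
\[
N_j(\Gamma_j^c)\le j^2e^{-j^a/8},\qquad
\int_{B_j\setminus\Gamma_j}e^{\Lambda_j}\,dN_j\le j^2e^{1-j^a/16}.
\]
Thus $Z_j=\int_{B_j}e^{\Lambda_j}\,dN_j\to1$. Since $d\pi_j/dN_j=\mathbf 1_{B_j}e^{\Lambda_j}/Z_j$, the result follows.
\end{proof}

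\subsection{Mixing at one noise level}

Let $Q$ be the pCN proposal kernel with step size $\delta$; it is reversible with respect to $\gamma$. For a probability measure $\pi=w\gamma$, the pCN kernel for $\pi$ accepts a proposed move from $x$ to $x'$ with probability $1\wedge w(x')/w(x)$. We allow $w$ to vanish.

\begin{lem}\label{lem:mix}
Let $\Pm$ be the pCN kernel for $\pi$. Let $N$ be a Gaussian measure whose Cameron--Martin unit ball is contained in that of $\gamma$. Suppose that a Borel set $\Gamma$ satisfies $N(\Gamma^c)+\pi(\Gamma^c)\le\zeta$, that $\frac12N\le\pi\le2N$ on $\Gamma$, and that a proposal from any point of $\Gamma$ is accepted with probability at least $\frac9{10}$. Then every probability measure $\nu\le2\pi$ satisfies
\[
\tv(\nu\Pm^n,\pi)^2\le e^{-c\delta n}+C\zeta\delta^{-1/2},
\]
with universal constants $c$ and $C$.
\end{lem}

\begin{proof}
For a Borel set $S$ let $F(S)=\int_S\Pm(x,S^c)\,d\pi=\int_{S^c}\Pm(x,S)\,d\pi$. Define
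\[
S_1=\{x\in S\cap\Gamma:\Pm(x,S^c)<\tfrac14\},\qquad
S_2=\{x\in S^c\cap\Gamma:\Pm(x,S)<\tfrac14\},
\]
and $S_3=\Gamma\setminus(S_1\cup S_2)$. Then $\pi(S_3)\le8F(S)$.

If $x\in S_1$ and $x'\in S_2$, the acceptance bound gives $Q(x,S)-Q(x',S)>0.3$. On the other hand, if $|x-x'|_H\le\sqrt\delta$, then
\[
\tv\bigl(Q(x,\cdot),Q(x',\cdot)\bigr)\le\frac{|x-x'|_H}{2\sqrt{\pi\delta}}<0.3,
\]
where $\pi$ under the square root is the number. So Lemma \ref{lem:iso} applies to $N$, $S_1$ and $S_2$ with $s=\sqrt\delta$. It yields
\[
\pi(S_3)\ge\tfrac12N(S_3)\ge\tfrac18\sqrt\delta\,\bigl(\pi(S_1)\wedge\pi(S_2)\bigr)-\tfrac12\zeta .
\]
Since $\pi(S)\wedge\pi(S^c)\le\pi(S_1)\wedge\pi(S_2)+\pi(S_3)+\zeta$, we obtain
\begin{equation}\label{eq:cheeger}
\pi(S)\wedge\pi(S^c)\le72\,\delta^{-1/2}\bigl(F(S)+\zeta\bigr).
\end{equation}

Let $\mathcal E(f)=\langle f,(I-\Pm)f\rangle_\pi$. Suppose that $0\le f\le2$, and let $f_\pm$ be the positive and negative parts of $f$ minus a median. Apply \eqref{eq:cheeger} to the sets $\{f_\pm^2>u\}$ and integrate over $u\in(0,4)$. By the Cauchy--Schwarz inequality,
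\[
\|f_\pm\|_{L^2(\pi)}^2\le72\,\delta^{-1/2}\bigl(\sqrt{2\mathcal E(f_\pm)}\,\|f_\pm\|_{L^2(\pi)}+4\zeta\bigr).
\]
As $\mathcal E(f_+)+\mathcal E(f_-)\le\mathcal E(f)$, there is a universal $C\ge1$ with
\begin{equation}\label{eq:wpi}
\Var_\pi(f)\le C\bigl(\delta^{-1}\mathcal E(f)+\zeta\delta^{-1/2}\bigr).
\end{equation}

The operator $Q$ is the square of another pCN proposal kernel, and so is positive on $L^2(\gamma)$. Therefore, for bounded $f$,
\[
\langle f,\Pm f\rangle_\pi\ge\int_0^\infty\bigl\langle f\mathbf 1_{\{w>u\}},Q(f\mathbf 1_{\{w>u\}})\bigr\rangle_\gamma\,du\ge0 .
\]
Thus $\Pm$ is positive too, and \eqref{eq:wpi} gives, for $0\le f\le 2$,
\[
\Var_\pi(\Pm f)\le\Var_\pi(f)-\mathcal E(f)\le(1-\delta/C)\Var_\pi(f)+\zeta\delta^{1/2}.
\]
Iterate this, starting from $f=d\nu/d\pi$. All iterates take values in $[0,2]$, and $\Pm^nf$ is the density of $\nu\Pm^n$.
\end{proof}

\subsection{Passing between noise levels}\label{sub:end}

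Let $\Pm_j$ be the pCN kernel for $\mu_j$ with $\delta=j^{-3}$. The variable $jW_j-(j-1)W_{j-1}$ is a white noise multiplied by $\sqrt{2j-1}$. By Fernique's theorem and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{eq:noise}
\|W_j\|_-\le\log j,\qquad\|jW_j-(j-1)W_{j-1}\|_-\le\sqrt j\,\log j
\end{equation}
for all large $j$.

\begin{lem}\label{lem:step}
There is a deterministic summable sequence $(\eta_j)$ such that, almost surely,
\[
\tv\bigl(\pi_{j-1}\Pm_j^{\,j^4},\pi_j\bigr)\le\eta_j\quad\text{for all large }j .
\]
\end{lem}

\begin{proof}
Let $\bar\Pm_j$ be the pCN kernel for $\pi_j$ with the same step size. It differs from $\Pm_j$ only by rejecting proposals outside $B_j$.

By \eqref{eq:noise}, the Lipschitz constant of $\Psi_j$ on $B_j$ is at most $L^2j^2\rho_j+Lj\log j\le Cj^2\rho_j$. Let $x\in\Gamma_j$ and $\|\xi\|\le j^a$. The proposal $x'$ satisfies $\|x'-x\|\le Cj^{a-3/2}\le\rho_j/2$. Hence $x'\in B_j$ and
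\[
|\Psi_j(x')-\Psi_j(x)|\le Cj^{1/2+2a-\beta},
\]
which tends to zero by \eqref{eq:a}. Also $\gamma(\|\xi\|>j^a)\le\zeta_j$ by Fernique's theorem. In view of Lemma \ref{lem:N} and Proposition \ref{prop:local}, the hypotheses of Lemma \ref{lem:mix} hold for $\bar\Pm_j$, $N_j$, $\Gamma_j$ and $\zeta_j$.

Let $\nu_j=\pi_{j-1}(\cdot\mid B_j)=\mu_{j-1}(\cdot\mid B_j)$. Since $\Gamma_{j-1}\subset B_j$, we have $\tv(\pi_{j-1},\nu_j)\le\zeta_{j-1}$. By \eqref{eq:noise} and \eqref{eq:a},
\[
\sup_{B_j}|\Psi_j-\Psi_{j-1}|\le L^2j\rho_j^2+L\sqrt j\,\rho_j\log j\to0,
\]
so $\nu_j\le2\pi_j$. It follows that $\nu_j\bar\Pm_j^n\le2\pi_j$ for all $n$.

Couple the chains with kernels $\Pm_j$ and $\bar\Pm_j$, both started from $\nu_j$. They agree until a proposal leaves $B_j$. At each step this has probability at most $2\pi_j(\Gamma_j^c)+\zeta_j\le3\zeta_j$. By Lemma \ref{lem:mix} we may therefore take
\[
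\eta_j=\zeta_{j-1}+3j^4\zeta_j+\bigl(e^{-cj}+Cj^{3/2}\zeta_j\bigr)^{1/2}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:init}
Let $\nu^{(J)}$ be the law of the state after Step 2 of Algorithm \ref{alg:anneal}, given $y_{j_0}$. Then $\tv(\nu^{(J)},\mu_{j_0})\to0$ in probability as $J\to\infty$.
\end{lem}

\begin{proof}
Let $w=d\mu_{j_0}/d\gamma$, and work on the event that \eqref{eq:noise} holds at $j_0$. Then $|\Psi_{j_0}|\le Cj_0^2$ on $B(\xd,\rho_*)$, a ball of positive prior measure. Hence $w\le M:=\exp(C'j_0^2)$ on $B_{j_0}$, and $M=J^{o(1)}$ by the choice of $j_0$. By contraction, $\vartheta:=\mu_{j_0}(w>M)\to0$ in probability. Note also that $\gamma(w>M)\le\vartheta/M$.

For $\delta=\frac12$ the proposals are independent draws from $\gamma$. Fix $K$ and let $n=\lceil KM\rceil$, so that $n\le J$ for large $J$. Run one chain from $\gamma$ and one from $\mu_{j_0}$, with the same proposals and the same uniform variables. With probability at least $1-(K+3)\vartheta$, both initial states and the first $n$ proposals have $w\le M$. On this event the chains merge as soon as a proposal $\xi$ and its uniform variable $u$ satisfy $u\le w(\xi)/M$. The latter has probability at least $(1-\vartheta)/M$ at each step. Thus
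\[
\tv(\nu^{(J)},\mu_{j_0})\le(K+3)\vartheta+e^{-K(1-\vartheta)} .
\]
Let $J\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tilde\lambda_J$ be the law of the output given $y_{j_0},\dots,y_J$. Since $j_0\to\infty$, the bound of Lemma \ref{lem:step} holds for all $j>j_0$ with probability tending to one. Markov kernels do not increase $\tv$, so on this event
\[
\tv(\tilde\lambda_J,\mu_J)\le\tv(\nu^{(J)},\mu_{j_0})+\mu_{j_0}(B_{j_0}^c)+\sum_{j>j_0}\eta_j+\mu_J(B_J^c).
\]
By Lemma \ref{lem:init} and contraction, the right side tends to zero in probability. The left side is bounded by one, so its expectation tends to zero. Finally, $\lambda_J$ is the conditional expectation of $\tilde\lambda_J$ given $y_J$, and $\tv$ is convex.
\end{proof}

\section{Results concerning inverse problems}\label{sec:apps}

\subsection{Consequences of a stability estimate}

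The usual route to contraction combines an estimate of $G(\xd)$ with a stability inequality [Vollmer (2013), Monard, Nickl and Paternain (2021), Nickl (2023)]. In the following almost-everywhere version the constants may grow arbitrarily fast, and the prior needs no rescaling.

\begin{prop}\label{prop:stab}
Let $K_1\subset K_2\subset\cdots$ be Borel sets whose union has full prior measure. Suppose that there are $p,\theta>0$ and constants $C_n$ such that:
\begin{enumerate}
\item[(1)] for each $\eta\in(0,1]$, the set $G(K_n)$ contains an $\eta$-net in $\Y$ with at most $\exp(C_n\eta^{-p})$ points;
\item[(2)] $\|x-x'\|\le C_n|G(x)-G(x')|^\theta$ for all $x,x'\in K_n$.
\end{enumerate}
Then the posterior contracts at $\gamma$-almost every truth with every exponent $\beta<2\theta/(2+p)$. In particular, if Assumption \ref{ass} holds and $2\theta/(2+p)>\frac12$, then the conclusions of Theorems \ref{thm:main} and \ref{thm:gauss} and Corollary \ref{cor:dim} hold for $\gamma$-almost every truth.
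\end{prop}

\begin{proof}
Choose $n(j)\to\infty$ so slowly that $C_{n(j)}\le\log j$ for large $j$. Put $\eta=j^{-2/(2+p)}$, so that $j^2\eta^2=\eta^{-p}\ge1$. Take points of $K_{n(j)}$ whose images form a net as in (1), and let $\hat x_j$ minimise $\Phi_j$ among them.

Let $\xd\in K_{n(j)}$ and $g=G-G(\xd)$. One of the chosen points, $x_*$, has $|g(x_*)|\le\eta$. Let $x$ be another, with $|g(x)|\ge\eta\log j$. Then $\Phi_j(x)-\Phi_j(x_*)$ is Gaussian, with mean at least $j^2|g(x)|^2/4$ and standard deviation at most $2j|g(x)|$. A union bound gives
\[
\PP_{\xd}\bigl(|g(\hat x_j)|\ge\eta\log j\bigr)\le\exp\bigl(\eta^{-p}(\log j-\tfrac1{128}\log^2j)\bigr),
\]
which is summable in $j$. By (2), almost surely $\|\hat x_j-\xd\|\le(\eta\log j)^\theta\log j$ for all large $j$. Apply Lemma \ref{lem:doob}.
\end{proof}

In the examples $K_n$ is the ball of radius $n$ in $C^9$. We use three standard facts on a smooth compact $d$-dimensional domain, possibly with boundary. A bounded subset of $H^s$ has an $\eta$-net in $L^2$ with $\exp(O(\eta^{-d/s}))$ points. The embedding $H^2\subset L^2$ is Hilbert--Schmidt when $d\le3$. For $0\le k<s$,
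\begin{equation}\label{eq:interp}
\|v\|_{H^k}\le C\|v\|_{L^2}^{1-k/s}\|v\|_{H^s}^{k/s},\qquad
\|v\|_{C^k}\le C\|v\|_{L^2}^{\tau}\|v\|_{C^s}^{1-\tau},\quad\tau=\frac{s-k}{s+d/2}.
\end{equation}

\subsection{Darcy flow}

Let $O\subset\mathbb R^d$, $d\le3$, be a smooth bounded domain, and let $f\in C^\infty(\bar O)$ satisfy $f\ge f_0>0$. For $x\in\X=C^1(\bar O)$ let $G(x)=u$ be the solution of
\[
-\nabla\cdot(e^x\nabla u)=f\ \text{ in }O,\qquad u=0\ \text{ on }\partial O .
\]
Take $\Y=L^2(O)$ and $\V=H^2(O)$.

\begin{theorem}\label{thm:darcy}
Let $\gamma$ be any centred Gaussian measure on $\X$ with $\gamma(C^9(\bar O))=1$. For $\gamma$-almost every truth, annealed pCN satisfies $\E_{\xd}\tv(\lambda_J,\mu_J)\to0$.
\end{theorem}

\begin{proof}
The operator $-\nabla\cdot(e^x\nabla\,\cdot\,)$ is an isomorphism from $H^2\cap H_0^1$ onto $L^2$, and it depends smoothly on $x\in C^1$. Hence Assumption \ref{ass} holds. By elliptic regularity, $G(K_n)$ is bounded in $H^{10}$, so we may take $p=d/10$.

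For stability we use the transport structure of the equation, as in Richter (1981). Let $x,x'\in K_n$ have solutions $u,u'$, and put $q=1-e^{x'-x}$. Then
\[
e^x\nabla u\cdot\nabla q-fq=\nabla\cdot(qe^x\nabla u)=\nabla\cdot\bigl(e^{x'}\nabla(u'-u)\bigr)=:F .
\]
Multiplying by $q$ and integrating by parts gives
\[
\int_OFq=\frac12\int_{\partial O}e^x(\partial_{\mathbf n}u)\,q^2-\frac12\int_Ofq^2 .
\]
By the maximum principle $u\ge0$, so the outward normal derivative $\partial_{\mathbf n}u$ is nonpositive. Hence $f_0\|q\|_{L^2}\le2\|F\|_{L^2}$, and therefore $\|x-x'\|_{L^2}\le C_n\|u-u'\|_{H^2}$. By \eqref{eq:interp}, condition (2) of Proposition \ref{prop:stab} holds with $\theta=\frac45\cdot\frac{16}{18+d}$. Finally,
\[
\frac{2\theta}{2+p}=\frac{256}{(18+d)(20+d)}\ge\frac{256}{483}>\frac12 .\qedhere
\]
\end{proof}

\subsection{The non-Abelian X-ray transform}

Let $\mathbb D$ be the closed unit disc. Parametrise its oriented chords by $\Sigma=S^1\times[-\frac\pi2,\frac\pi2]$, recording the entry point and the angle with the inward normal. Let $\X=C^2(\mathbb D;\mathfrak{so}(k))$. Along a chord $c(t)$ of unit speed, solve the matrix equation $\dot Z+x(c(t))Z=0$, with $Z=I$ at the exit point. The value of $Z$ at the entry point defines a function $G(x):\Sigma\to SO(k)$. Take $\Y=L^2(\Sigma;\mathbb R^{k\times k})$ and $\V=H^2(\Sigma;\mathbb R^{k\times k})$.

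Monard, Nickl and Paternain (2021) prove the stability estimate
\begin{equation}\label{eq:MNP}
\|x-x'\|_{L^2(\mathbb D)}\le C\,\|G(x)G(x')^{-1}-I\|_{H^1(\Sigma)},
\end{equation}
where $C$ is bounded for $x,x'$ in bounded subsets of $C^1$. The sampling guarantee of Bohr and Nickl (2024) for this problem assumes a warm start.

\begin{theorem}\label{thm:xray}
Let $\gamma$ be any centred Gaussian measure on $\X$ with $\gamma(C^9)=1$. For $\gamma$-almost every truth, annealed pCN satisfies $\E_{\xd}\tv(\lambda_J,\mu_J)\to0$.
\end{theorem}

\begin{proof}
The length of a chord is a smooth function on $\Sigma$. Rescale each chord to the unit interval and expand the solution in iterated integrals. This shows that, for every integer $s\ge0$, the map $G:C^s(\mathbb D)\to C^s(\Sigma)$ is smooth and bounded on bounded sets. So Assumption \ref{ass} holds, and we may take $p=\frac29$. Since $G(x')^{-1}$ is the transpose of $G(x')$, the right side of \eqref{eq:MNP} is at most $C_n\|G(x)-G(x')\|_{H^1}$ on $K_n$. By \eqref{eq:interp}, condition (2) of Proposition \ref{prop:stab} holds with $\theta=\frac89\cdot\frac7{10}$. Then $2\theta/(2+p)=\frac{14}{25}>\frac12$.
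\end{proof}

\section{Conclusion}\label{sec:concl}

For twice differentiable forward maps, contraction faster than $\sqrt\eps$ makes the posterior computable from a cold start, in a number of steps that is polynomial in $1/\eps$ and independent of the dimension. No slower polynomial rate does so. The same derivative-free algorithm works throughout the tractable range. In the examples, the only problem-specific input besides smoothness is a stability estimate of the kind already used to prove consistency. Whenever such an estimate loses a fixed number of derivatives, interpolation makes $\theta$ close to $1$ and $p$ close to $0$ for smooth priors, and the threshold is exceeded.

The results have limits. Theorem \ref{thm:main} is asymptotic, and the noise level below which the error is small depends on the problem. Corollary \ref{cor:dim} does not quantify how fine the discretisation must be. At an individual truth, contraction is a hypothesis; in the examples we have verified it only almost everywhere. We have treated white noise observations and have not tried to optimise the exponent $5$. Theorem \ref{thm:lower} is a black-box statement, so a particular equation with $\beta\le\frac12$ may still be tractable by other means. Problems with logarithmic stability, such as the Calder\'on problem, are the natural next case.

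\appendix
\section{Appendix: Gaussian measures}

We refer to Bogachev (1998) for Fernique's theorem, the Cameron--Martin formula, and the Gaussian Poincar\'e and isoperimetric inequalities. Gaussian measures on separable Banach spaces are log-concave. This property is preserved by continuous affine maps and by conditioning on closed convex sets [Borell (1974)]. The first lemma is due to Borell.

\begin{lem}\label{lem:borell}
Let $\nu$ be a log-concave probability measure and $U$ a continuous seminorm with $\nu(U\le1)\ge\frac23$. Then $\nu(U>s)\le2^{-(s+1)/2}$ for $s\ge1$. In particular, $\int e^{U/4}\,d\nu\le C_0$ for a universal constant $C_0$.
\end{lem}

\begin{proof}
The set $\{U>1\}$ contains $\frac2{s+1}\{U>s\}+\frac{s-1}{s+1}\{U\le1\}$. Hence $\frac13\ge\nu(U>s)^{2/(s+1)}(\frac23)^{(s-1)/(s+1)}$.
\end{proof}

\begin{lem}\label{lem:global}
If $\nu$ is a log-concave probability measure and $\nu(B(z,r))\ge0.9\,\nu(B(z,5r))>0$, then $\nu(B(z,r))\ge0.72$.
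\end{lem}

\begin{proof}
The function $F(s)=\nu(B(z,sr))$ is log-concave, positive for $s\ge1$, and tends to one. In particular it is continuous on $(1,\infty)$. It suffices to show that $F(5)\ge0.8$. If not, there is $s>5$ with $F(5)=0.8F(s)$. The measure $\nu(\cdot\mid B(z,sr))$ is log-concave and gives mass at least $0.72$ to $B(z,r)$. By Lemma \ref{lem:borell} it gives mass at most $\frac18$ to the complement of $B(z,5r)$. But this mass equals $\frac15$.
\end{proof}

\begin{lem}\label{lem:BL}
Let $\nu$ be a Gaussian measure $N$ conditioned on a closed convex set of positive measure. Then $\Var_\nu(\ell)\le\Var_N(\ell)$ for every measurable linear functional $\ell$.
\end{lem}

\begin{proof}
Under $N$ write $x=m+\xi v+x^\perp$. Here $\xi$ is $\ell$ centred and normalised, $v$ is a Cameron--Martin vector, and $x^\perp$ is Gaussian and independent of $\xi$. By log-concavity of the law of $x^\perp$, the density of $\xi$ under $\nu$ is the standard normal density times a log-concave function. The one-dimensional inequality of Brascamp and Lieb (1976) gives $\Var_\nu(\xi)\le1$.
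\end{proof}

\begin{lem}\label{lem:iso}
Let $N$ be a Gaussian measure with Cameron--Martin unit ball $\mathcal B$. If Borel sets $S_1,S_2$ satisfy $(S_1+s\mathcal B)\cap S_2=\emptyset$ for some $s>0$, then
\[
1-N(S_1)-N(S_2)\ge\tfrac12s\,\bigl(N(S_1)\wedge N(S_2)\bigr).
\]
\end{lem}

\begin{proof}
We may assume that both sets have positive measure. Let $F$ be the standard normal distribution function, and define $u,u'$ by $F(u)=N(S_1)$ and $F(u')=1-N(S_2)$. The Gaussian isoperimetric inequality gives $u'\ge u+s$. On $[u,u']$ we have $F'\ge\frac12(F\wedge(1-F))\ge\frac12(N(S_1)\wedge N(S_2))$. Integrate over this interval.
\end{proof}

\section*{References}
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Alberti, G. S. and Santacesaria, M. (2022). Infinite-dimensional inverse problems with finite measurements. \emph{Arch. Ration. Mech. Anal.} \textbf{243}.

Andrieu, C., Lee, A., Power, S. and Wang, A. Q. (2024). Explicit convergence bounds for Metropolis Markov chains: isoperimetry, spectral gaps and profiles. \emph{Ann. Appl. Probab.} \textbf{34}.

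Bandeira, A. S., Maillard, A., Nickl, R. and Wang, S. (2023). On free energy barriers in Gaussian priors and failure of cold start MCMC for high-dimensional unimodal distributions. \emph{Philos. Trans. Roy. Soc. A} \textbf{381}.

Belloni, A. and Chernozhukov, V. (2009). On the computational complexity of MCMC-based estimators in large samples. \emph{Ann. Statist.} \textbf{37}.

Beskos, A., Roberts, G., Stuart, A. and Voss, J. (2008). MCMC methods for diffusion bridges. \emph{Stoch. Dyn.} \textbf{8}.

Bogachev, V. I. (1998). \emph{Gaussian Measures}. Amer. Math. Soc.

Bohr, J. and Nickl, R. (2024). On log-concave approximations of high-dimensional posterior measures and stability properties in non-linear inverse problems. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{60}.

Borell, C. (1974). Convex measures on locally convex spaces. \emph{Ark. Mat.} \textbf{12}.

Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} \textbf{22}.

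Carigi, G., Glatt-Holtz, N. E., Mondaini, C. F. and Senn, G. (2026). On the mixing properties of some preconditioned multiproposal Markov chain Monte Carlo algorithms. arXiv:2607.04466.

Chopin, N. (2002). A sequential particle filter method for static models. \emph{Biometrika} \textbf{89}.

Cotter, S. L., Roberts, G. O., Stuart, A. M. and White, D. (2013). MCMC methods for functions: modifying old algorithms to make them faster. \emph{Statist. Sci.} \textbf{28}.

de Hoop, M. V., Qiu, L. and Scherzer, O. (2015). An analysis of a multi-level projected steepest descent iteration for nonlinear inverse problems in Banach spaces subject to stability constraints. \emph{Numer. Math.} \textbf{129}.

Hairer, M., Stuart, A. M. and Vollmer, S. J. (2014). Spectral gaps for a Metropolis--Hastings algorithm in infinite dimensions. \emph{Ann. Appl. Probab.} \textbf{24} 2455--2490.

Helin, T. and Kretschmann, R. (2022). Non-asymptotic error estimates for the Laplace approximation in Bayesian inverse problems. \emph{Numer. Math.} \textbf{150}.

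Kantas, N., Beskos, A. and Jasra, A. (2014). Sequential Monte Carlo methods for high-dimensional inverse problems: a case study for the Navier--Stokes equations. \emph{SIAM/ASA J. Uncertain. Quantif.} \textbf{2}.

Kim, M. and Rao, V. (2026). Spectral gap inheritance for Metropolis--Hastings with reversible proposals. arXiv:2611.02381.

Lov\'asz, L. and Simonovits, M. (1993). Random walks in a convex body and an improved volume algorithm. \emph{Random Structures Algorithms} \textbf{4}.

Monard, F., Nickl, R. and Paternain, G. P. (2021). Consistent inversion of noisy non-Abelian X-ray transforms. \emph{Comm. Pure Appl. Math.} \textbf{74}.

Neal, R. M. (2001). Annealed importance sampling. \emph{Stat. Comput.} \textbf{11}.

Nickl, R. (2023). \emph{Bayesian Non-linear Statistical Inverse Problems}. EMS Press.

Nickl, R. and Wang, S. (2024). On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. \emph{J. Eur. Math. Soc.} \textbf{26}.

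Richter, G. R. (1981). An inverse problem for the steady state diffusion equation. \emph{SIAM J. Appl. Math.} \textbf{41}.

Rudolf, D. and Sprungk, B. (2018). On a generalization of the preconditioned Crank--Nicolson Metropolis algorithm. \emph{Found. Comput. Math.} \textbf{18}.

Schillings, C., Sprungk, B. and Wacker, P. (2020). On the convergence of the Laplace approximation and noise-level-robustness of Laplace-based Monte Carlo methods for Bayesian inverse problems. \emph{Numer. Math.} \textbf{145}.

Stuart, A. M. (2010). Inverse problems: a Bayesian perspective. \emph{Acta Numer.} \textbf{19}.

Vollmer, S. J. (2013). Posterior consistency for Bayesian inverse problems through stability and regression results. \emph{Inverse Problems} \textbf{29}.

Wang, S. (2026). Global polynomial-time estimation in statistical nonlinear inverse problems via generalized stability. Preprint.

Xun, Z., Gupta, S. and Price, E. (2025). Posterior sampling by combining diffusion models with annealed Langevin dynamics. Preprint.

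\end{document}
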